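\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\EE{\mathbb{E}}
\newcommand\sphere{\mathbb{S}}
\newcommand\CI{\mathcal{C}^\infty}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\sA{\mathsf{A}}
\newcommand\sV{\mathsf{V}}
\newcommand\sn{\mathsf{n}}
\newcommand\st{\mathsf{t}}
\newcommand\one{\mathbf{1}}
\newcommand\Id{\mathrm{Id}}
\newcommand\WF{\mathrm{WF}}
\newcommand\ret{\mathrm{ret}}
\newcommand\adv{\mathrm{adv}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\supp{\operatorname{supp}}
\newcommand\re{\operatorname{Re}}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
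\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Relaxation of interacting quantum fields]{On the relaxation of
interacting quantum fields on black hole spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider interacting scalar quantum fields on spacetimes which settle
down to de Sitter space or to a Kerr-de Sitter black hole. If classical
linear waves decay, then to all orders of perturbation theory every Hadamard
state converges to the same stationary state. For massless fields we derive
instead Starobinsky's stochastic equation, with coefficients given by the
geometry of the horizons. The proofs treat the smoothing ambiguity of the
Feynman parametrix, and its multilinear analogues, as dynamical variables.
\end{abstract}

\maketitle

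\section{Introduction and main results}
In this paper we determine the late time behavior of interacting scalar
quantum fields on spacetimes which settle down to de Sitter space, or to a
black hole with positive cosmological constant. We work to all orders in
renormalized perturbation theory. If classical linear waves decay, we show
that all correlation functions converge, and that the limits depend neither
on the initial state nor on the way in which the black hole formed. For
massless fields the correlation functions grow, and we prove that their
growth is described by Starobinsky's stochastic equation.

We begin with free fields. Let $P=-\Box_g+m^2$ on a globally hyperbolic
spacetime of signature $(-,+,+,+)$, let $E_\ret$, $E_\adv$ be its retarded
and advanced inverses, and let $G=E_\ret-E_\adv$. Duistermaat and H\"ormander
\cite{DH} constructed a Feynman parametrix for $P$, determined up to a smooth
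kernel. Its role in quantum field theory was explained by Radzikowski
\cite{Rad}: a {\em Hadamard two-point function} is a positive bisolution $W$
such that $W-\overline W=-\imath G$ and $E_\adv+\imath W$ is a Feynman
parametrix. The last condition says that
\begin{equation}\label{eq:Hadamard}
W+\imath G\Pi\ \text{has a smooth kernel},
\end{equation}
where $\Pi\in\Psi^0$ is properly supported, is microlocally the identity at
the null covectors which are negative on future timelike vectors, and is
microlocally zero at the other null covectors. Vasy \cite{Vasy:Pos} fixed the
smooth ambiguity by using the inverse of a Fredholm problem, and proved a
positivity property of this inverse by a `boundary pairing' at the radial
points of the Hamilton flow; see \cite{VW,MV,Amar} for later work. The final
section of \cite{Vasy:Pos} explains that on asymptotically de Sitter spaces
the resulting propagator is still expected to depend on auxiliary choices.

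In the presence of horizons one expects that the {\em dynamics} removes the
ambiguity: whichever state one starts with, at late times one should see only
Hawking radiation \cite{Hawking}. For free fields there are theorems of this
kind by Fredenhagen and Haag \cite{FH}, Bachelot \cite{Bachelot}, H\"afner
\cite{Hafner} and Drouot \cite{Drouot}. The expected limit is the {\em Unruh
state}. It was shown to be Hadamard by Hollands, Wald and Zahn \cite{HWZ} on
Reissner-Nordstr\"om-de Sitter spaces and by Klein \cite{Klein} on a range of
Kerr-de Sitter spaces; see H\"afner and Klein \cite{HaK} for Kerr spaces.

Much less is known for interacting fields. Here the vertices of Feynman
diagrams are integrated over the entire past of the observer, where the
singularities of the propagators accumulate at the horizons and at the trapped
set. Such integrals may grow with time, and it has been argued that this
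happens for asymptotically flat black holes \cite{AGP}. On exact de Sitter
space, Hollands \cite{Hollands} and Marolf and Morrison \cite{MM} showed that
massive fields relax at all orders, by estimating Feynman integrals continued
from the sphere. That method relies on the exact symmetry and on the Riemannian
section. For black hole horizons, the rigorous results we know of on
perturbative corrections and on relaxation are a one-loop computation in
Rindler space \cite{CMP} and a two-dimensional fermionic model \cite{BG}. For
massless fields on de Sitter space, Starobinsky \cite{Star,SY} proposed that
the fastest growing terms are those of a one-dimensional diffusion. There are
several derivations in the physics literature \cite{TW,GS,BS,Mir}, but we know
of no mathematical proof.

Our aim is to show that both questions are decided by the decay of {\em smooth
solutions of the classical linear equation}. We now describe the setting. Let
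$\Sigma$ be a compact connected three-manifold with boundary, with boundary
defining function $x$. Let $g_0$ be a Lorentzian metric on $\RR_t\times\Sigma$
which is invariant under the time translations $\Theta_s$, and let $g$ be a
Lorentzian metric on $[0,\infty)\times\Sigma$. We assume throughout:
\begin{enumerate}
\item For both metrics $dt$ is timelike, and $t$ increases to the future. For
some $x_0>0$, $dx$ is timelike in $x\leq x_0$, and $x$ decreases to the future
there.
\item For some $\beta>0$, $g-g_0$ and all its derivatives are
$O(e^{-\beta t})$.
\item There is no unbounded blue-shift: along the null bicharacteristics of
$g_0$ the covector satisfies $|\xi(t)|\leq C|\xi(t')|$ for $t\geq t'$, in a
stationary norm.
\end{enumerate}
By (i), past directed causal curves cannot leave the sets $\{x\geq\delta\}$,
$\delta\leq x_0$. Thus $M=(0,\infty)\times\Sigma^\circ$ is globally
hyperbolic, and the forward Cauchy problem needs no boundary conditions. We
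write $U(t,t')$, resp.\ $U_0(t-t')$, $t\geq t'$, for the evolution of smooth
Cauchy data $(u,\pa_tu)$ of solutions of $Pu=0$ for $g$, resp.\ $g_0$. For
operators between Fr\'echet spaces, $T_t=O(c(t))$ means that the family
$T_t/c(t)$ is equicontinuous, so {\em any finite loss of derivatives is
allowed}. Our analytic hypothesis is that for some $\alpha>0$ either
\begin{equation}\label{eq:decay}
U_0(t)=O(e^{-\alpha t}),
\end{equation}
or $m=0$ and, with $\one$ the Cauchy data of the constant $1$ and $q$ a
continuous linear functional,
\begin{equation}\label{eq:decay0}
U_0(t)=\one\otimes q+O(e^{-\alpha t}).
\end{equation}

The first example is de Sitter space, $g_0=-dt^2+|dy-Hy\,dt|^2$, with $\Sigma$
a ball $|y|\leq R$ in $\RR^3$, $R>H^{-1}$. The second is the subextremal
Kerr-de Sitter ($\mathsf Q=0$) or Reissner-Nordstr\"om-de Sitter ($a=0$)
metric, given by
\begin{equation}\label{eq:KdS}
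\varrho^2g_0^{-1}=\Delta\pa_r^2
-\frac{((r^2+a^2)\pa_t+\Xi a\pa_\psi)^2}{\Delta}
+\Delta_\vartheta\pa_\vartheta^2
+\frac{(a\sin^2\vartheta\,\pa_t+\Xi\pa_\psi)^2}{\Delta_\vartheta\sin^2\vartheta}.
\end{equation}
Here $\Lambda>0$, $\varrho^2=r^2+a^2\cos^2\vartheta$, and
$$
\Delta=(r^2+a^2)\big(1-\tfrac{\Lambda}{3}r^2\big)-2\mathsf Mr+\mathsf Q^2,\quad
\Delta_\vartheta=1+\tfrac{\Lambda}{3}a^2\cos^2\vartheta,\quad
\Xi=1+\tfrac{\Lambda}{3}a^2.
$$
The event and cosmological horizons lie at the two largest zeros $r_1<r_2$ of
$\Delta$. As usual, we add functions of $r$ to $t$ and $\psi$ so that $g_0$ is
smooth across the future horizons and $dt$ is timelike, and we take for
$\Sigma$ a slight enlargement of $[r_1,r_2]\times\sphere^2$. The hypotheses
are discussed for these examples in Section~\ref{sec:examples}. In particular,
$g$ can be any of the vacuum metrics, without symmetry, given by the nonlinear
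stability theorem of Hintz and Vasy \cite{HV:Stab}.

Next we recall perturbative quantum field theory, as constructed by Brunetti
and Fredenhagen \cite{BF} and Hollands and Wald \cite{HW1,HW2,HW3}. Pairings
$\langle\cdot,\cdot\rangle$ are bilinear and use the metric density. Call a
tuple of covectors {\em one-sided} if all of its entries lie in the closed
future cone, or all lie in the closed past cone; zero entries are allowed. Fix
a Hadamard two-point function $W$. The algebra $\cA$ of Wick polynomials
consists of the polynomial functions
$A(u)=\sum_n\langle a_n,u^{\otimes n}\rangle$ of a smooth solution $u$, where
the $a_n$ are compactly supported symmetric distributions with no one-sided
tuples in their wave front sets. The product is
\begin{equation}\label{eq:Wick}
(A_1A_2)(u)=\sum_l\frac{1}{l!}
\big\langle A_1^{(l)}(u),W^{\otimes l}A_2^{(l)}(u)\big\rangle,
\end{equation}
and different choices of $W$ give canonically isomorphic algebras. A {\em
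Hadamard functional} is one of the form
$$
\omega(A)=\sum_n\langle a_n,w_n\rangle,
$$
where the {\em moments} $w_n\in\CI(M^n)$ are symmetric and are annihilated by
$P$ in each variable. This notion does not depend on $W$. The positive ones
with $w_0=1$ are the Hadamard states, quasifree or not \cite{HR}. We allow the
moments to be formal power series in a coupling constant $\lambda$.

A {\em local field} $\cO$ is a scalar polynomial in the field $\phi$, the
curvature and their covariant derivatives, and $\cO(f)=\int f\cO\,dg$ for
$f\in\CI_c$. (Tensor fields, such as the stress-energy tensor, can be included
by using tensorial $f$.) We fix once and for all a locally covariant
prescription for the time-ordered products. For a sum $F$ of such $\cO(f)$ it
gives a formal series $S(F)=T\exp(\imath F)$ with coefficients in $\cA$. This
is unitary for real $F$, and
\begin{equation}\label{eq:causal}
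S(F_1+F_2+F_3)=S(F_1+F_2)S(F_2)^{-1}S(F_2+F_3)
\end{equation}
if $\supp F_1\cap J^-(\supp F_3)=\emptyset$.

Let the interaction $\cV$ be a real local field, of degree $p\geq 1$ in
$\phi$. Let $\chi(t)$ be a {\em switching function}, i.e.\ a smooth real
function which is $0$ near $t=0$ and $1$ for large $t$. Fix an arbitrarily
small $\delta>0$, and a real $\zeta\in\CI(\Sigma)$ which is $1$ in
$x\geq2\delta$ and is supported in $x>\delta$. With
$I[\chi]=-\lambda\cV(\chi\zeta)$, the interacting fields are
$$
\cO(f)_\chi=-\imath\frac{d}{dz}\Big|_{z=0}
S(I[\chi])^{-1}S\big(I[\chi]+z\cO(f)\big)\in\cA[[\lambda]],
\qquad \supp f\subset\{x>2\delta\}.
$$
Here $\chi$ is understood to be cut off at a time later than $\supp f$. By
\eqref{eq:causal} and (i), {\em neither this cutoff nor $\zeta$ affects the
result}. An {\em observable} is a formal product
$B=\cO_1(f_1)\cdots\cO_n(f_n)$. We let $B_\chi$ be the product of the
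corresponding interacting fields, and $B^s$ the observable with test functions
$f_i^s=f_i\circ\Theta_{-s}$, moved forward by time $s$. Given a Hadamard
functional $\omega$ with $w_0=1$, the `in-in' correlation functions are
$$
\EE(B)=\omega(B_\chi)\in\Cx[[\lambda]].
$$
Estimates on formal series are always meant coefficient by coefficient.

Our first main result is the following.

\begin{thm}\label{thm:main}
Suppose that \eqref{eq:decay} holds. For each observable $B$ there is
$\EE_\infty(B)\in\Cx[[\lambda]]$ such that for every metric $g$ tending to
$g_0$ as above, every switching function $\chi$ and every Hadamard functional
$\omega$ with $w_0=1$,
$$
\EE(B^s)=\EE_\infty(B)+O(s^{-\infty}),\qquad s\to\infty.
$$
If $g=g_0$ for large $t$, the error is $O(e^{-\alpha's})$ for all
$\alpha'<\alpha$.
\end{thm}

\begin{rem}
The limit is stationary, and the proof shows that it is again given by a
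Hadamard functional. In the examples its term of order zero is the Unruh or
Bunch-Davies state, and it is positive in the sense of formal series; see
Section~\ref{sec:examples}. Thus the theorem constructs an {\em interacting
Unruh state} and shows that it attracts all Hadamard states. The interaction
need not be renormalizable, although the late time radiation originates in
modes of unbounded frequency. Some decay of classical waves is necessary, as
coherent states of the free field show.
\end{rem}

For massless fields we take $g_0$ to be one of the examples above. Let $\sA_i$
and $\kappa_i>0$ be the areas and the surface gravities (relative to $t$) of
its one or two horizons, and let $\sA=\sum\sA_i$. Let $\Omega$ be the region
bounded by the horizons, and $\sV$ its spacetime volume per unit time. Put
\begin{equation}\label{eq:L0}
\cL_0=\frac{D}{2}\pa_\varphi^2-\lambda\gamma\cV'(\varphi)\pa_\varphi,\qquad
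D=\frac{\sum\kappa_i\sA_i}{\pi\sA^2},\qquad\gamma=\frac{\sV}{\sA}.
\end{equation}
We filter $\Cx[\varphi][[\lambda]]$ by giving $\lambda^j\varphi^n$ the {\em
order} $n-pj$; then $\cL_0$ lowers the order by at least $2$.

\begin{thm}\label{thm:massless}
Suppose that \eqref{eq:decay0} holds and that $\cV=\cV(\phi)$ is a polynomial.
There are a $\Cx[[\lambda]]$-linear operator $\cL$ on
$\Cx[\varphi][[\lambda]]$, such that $\cL1=0$ and $\cL-\cL_0$ lowers the order
by at least $4$, and elements $\pi_B\in\Cx[\varphi][[\lambda]]$, with the
following property. For all $g,\chi,\omega$ as in Theorem~\ref{thm:main} there
is a $\Cx[[\lambda]]$-linear functional $\mu$, with $\mu(1)=1$, such that for
all observables $B$
\begin{equation}\label{eq:Markov}
\EE(B^s)=\mu\big(e^{s\cL}\pi_B\big)+O(s^{-\infty}).
\end{equation}
If $\cV$ is a multiple of $\phi^p$ and $B=\phi(f_1)\cdots\phi(f_n)$, then the
coefficient of $\lambda^j$ in
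\begin{equation}\label{eq:leading}
\EE(B^s)-\Big(\prod_i\int f_i\,dg_0\Big)
\big(e^{s\cL_0}\varphi^n\big)\big|_{\varphi=0}
\end{equation}
is $O(s^{(n+pj-1)/2})$, while in the second term alone it is a multiple of
$s^{(n+pj)/2}$.
\end{thm}

\begin{rem}
The operator $\cL_0$ generates the diffusion
$d\varphi=-\lambda\gamma\cV'(\varphi)\,ds+\sqrt D\,d\mathsf B_s$, with
$\mathsf B$ a Brownian motion. On de Sitter space $D=H^3/4\pi^2$ and
$\gamma=1/3H$, so this is Starobinsky's equation, and \eqref{eq:leading} is
the `leading logarithm' statement of \cite{SY,TW}. Formula \eqref{eq:Markov}
says that all the other non-decaying terms are also governed by a single
variable, as argued in \cite{GS,Mir}. For black holes the classical
coefficient $\gamma$ appears in \cite{GKT}. The invariant density of $\cL_0$
is $\exp(-\lambda\sV\cV/\mathsf T)$, where $\mathsf T$ is the mean of the
Hawking temperatures $\kappa_i/2\pi$ weighted by area.
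\end{rem}

The mechanism is already visible for the free field on $g_0$, where it is a
variant of the observation in \cite{HWZ} that differences of Hadamard
two-point functions decay like classical waves. It singles out a Feynman
propagator, i.e.\ a Feynman parametrix which is an exact two-sided inverse.

\begin{prop}\label{prop:free}
Suppose that \eqref{eq:decay} holds. Then $(\RR\times\Sigma^\circ,g_0)$ has
exactly one stationary Feynman propagator $E$. Both $\imath(E_\adv-E)$ and
$\imath(E_\ret-E)$ are positive.
\end{prop}

\begin{proof}
Let $W$ be any Hadamard two-point function for $g_0$. Then
\begin{equation}\label{eq:R}
R=\Theta_1^*W-W
\end{equation}
is a smooth bisolution. Applying \eqref{eq:decay} in both variables, we see
that $\Theta_k^*W-W=\sum_{0\leq l<k}\Theta_l^*R$ converges in $\CI$. Hence
$W_\infty=\lim\Theta_k^*W$ is a Hadamard two-point function invariant under
$\Theta_1$. By \eqref{eq:decay} again, a smooth bisolution invariant under
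$\Theta_1$ vanishes. This shows that $\Theta_s^*W_\infty=W_\infty$ for all
$s$, and that $E=E_\adv+\imath W_\infty$ is the only stationary Feynman
propagator. The two differences are $W_\infty$ and $\overline{W_\infty}$.
\end{proof}

To include interactions we do not estimate long Feynman integrals. After each
unit of time we absorb the past of the interaction into the state, using the
cocycle employed by Fredenhagen and Lindner \cite{FL} to construct thermal
states on Minkowski space. The new state again has smooth moments, cf.\
\cite{HR}. These satisfy a {\em triangular} linear recursion, whose diagonal
is the classical evolution. All singularities, and all of renormalization, are
confined to one time step. Because of the triangularity, the derivatives lost
in this step, and those lost to trapping, do no harm.

\section{Relaxation in the algebra of Wick polynomials}\label{sec:massive}
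In this section we assume either \eqref{eq:decay} or \eqref{eq:decay0}, until
the proof of Theorem~\ref{thm:main}. Cauchy data are taken on
$\Sigma_\delta=\{x\geq\delta\}$; the hypotheses pass to $\Sigma_\delta$ by
extension and restriction. Write $\|\cdot\|_N$ for the norm of
$H^{N+1}\oplus H^N$. Let $\cD_n$ be the Fr\'echet space of smooth symmetric
Cauchy data in $n$ variables on $\Sigma_\delta^n$, with $\cD_0=\Cx$. Its
topology is given by the Hilbert tensor powers of the norms $\|\cdot\|_N$, so
estimates for operators on $\cD_1$ pass to their tensor powers.

\begin{lemma}\label{lem:bounded}
On $\cD_1$ we have $U(t,t')=O(1)$, uniformly in $t\geq t'\geq0$.
\end{lemma}

\begin{proof}
Extend $g$ and $g_0$ from $\Sigma$ to a closed manifold, keeping (ii) and
keeping $dt$ timelike, and let $\tilde U$ be the evolution there. By the
energy estimate its norm with respect to $\|\cdot\|_0$ is at most
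$Ce^{c_0(t-t')}$, with $c_0>0$. Let $L$ be a scalar pseudodifferential
operator of order $N\geq1$, supported in $\Sigma^\circ$ and elliptic over
$\Sigma_\delta$, and fix $T$. By Egorov's theorem, applied on the two halves
of the characteristic set, $L\tilde U(t'+T,t')=\tilde U(t'+T,t')L'$ up to
lower order terms, where $L'$ is a matrix pseudodifferential operator whose
principal symbol is obtained by transport along the null bicharacteristics.
For $t'$ large, depending on $T$, this symbol has a bound independent of $T$,
by (i)--(iii). Composing with an extension operator we get, for such $t'$,
$$
\|U(t'+T,t')v\|_N\leq C_Ne^{c_0T}\|v\|_N+C_{N,T}\|v\|_{N-1}.
$$
The constants are uniform in $t'$ by (ii). Fix $c>c_0$, not a multiple of
$\beta$, and take $T$ with $C_Ne^{c_0T}\leq\frac12e^{cT}$. Iteration and
induction on $N$ give $\|U(t,t')v\|_N\leq C_N'e^{c(t-t')}\|v\|_N$, with the
{\em same} $c$ for all $N$.

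Since $U_0=O(1)$, Duhamel's formula now gives
$$
U(t,t')=U_0(t-t')+\int_{t'}^tU_0(t-r)\,O(e^{-\beta r})\,U(r,t')\,dr
=O\big(1+e^{(c-\beta)(t-t')}\big).
$$
Repeating this step finitely many times proves the lemma.
\end{proof}

Besides \eqref{eq:causal} we use the following properties of time-ordered
products, established in \cite{HW2} and, for fields with derivatives, in
\cite{HW3}.
\begin{itemize}
\item[(a)] {\em Local covariance.} The algebras and the time-ordered products
are compatible with isometric embeddings which preserve the orientations and
have causally convex image.
\item[(b)] {\em Wick expansion.} The time-ordered product of
$\cO_1(f_1),\ldots,\cO_n(f_n)$ is a finite sum of terms
$\int\st(y_1,\ldots,y_n)\prod_if_i(y_i)\tilde\cO_i(u)(y_i)$. Here the
$\tilde\cO_i$ are submonomials of the $\cO_i$, and the distributions $\st$ are
expectation values of time-ordered products in the quasifree state of $W$. The
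sum equals the pointwise product of the $\cO_i(f_i)$, up to terms of degree at
most $\sum\deg\cO_i-2$.
\item[(c)] {\em Microlocal spectrum condition and smoothness.} The set
$\WF(\st)$ contains no one-sided tuple. More generally, let $g^{(\tau)}$ be a
smooth family of metrics. Let $W^{(\tau)}$ be a smooth family of Hadamard
two-point functions, meaning that the spacetime part of each element of its
wave front set in $(\tau,y,y')$ lies in $\WF(W^{(\tau)})$. Then no element of
the wave front set of $\st$ in $(\tau,y_1,\ldots,y_n)$ has a one-sided (in
particular, zero) spacetime part.
\end{itemize}

Fix a smooth real $\theta(t)$ which is $0$ for $t\leq1$ and $1$ for $t\geq2$,
and let $\theta_k=\theta(\cdot-k)$. For small $|\tau|$ define metrics on
$\RR\times\Sigma$ by
$$
g^{(\tau)}=g_0+\theta_{-3}\,(\Theta_{1/\tau}^*g-g_0)\ \text{for}\ \tau>0,
\qquad g^{(\tau)}=g_0\ \text{for}\ \tau\leq0.
$$
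By (ii) this is a smooth family, and it satisfies (i). Fix a Hadamard
two-point function $W$ for $g_0$, and let $W^{(\tau)}$ be the one for
$g^{(\tau)}$ which agrees with $W$ in $t<-2$. This family is smooth, since the
Cauchy evolution is a Fourier integral operator depending smoothly on $\tau$.
For large integers $k$, $\Theta_k$ identifies the region $t>-1$ of $g^{(1/k)}$
with the region $t>k-1$ of $g$. We let $W_k$ be the two-point function on the
latter region corresponding to $W^{(1/k)}$.

\begin{lemma}\label{lem:mult}
If $A$ is a time-ordered product and $\omega$ is a Hadamard functional, then
$\omega(A\,\cdot)$ and $\omega(\cdot\,A)$ are Hadamard functionals.

Suppose that $A$ is formed with $g^{(\tau)}$, with fixed test functions
supported in the interior of $K=[0,T]\times\Sigma_\delta$, and that moments
are taken relative to $W^{(\tau)}$. Then on $K^n$ the new $n$th moment is a
finite sum of continuous linear maps $\CI(K^{n'})\to\CI(K^n)$ applied to the
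moments of $\omega$. These maps differ from their values at $\tau=0$ by
$O(\tau^\infty)$.
\end{lemma}

\begin{proof}
Write a term in (b) as $\langle a,u^{\otimes l}\rangle$. Then $a$ is obtained
from $\st$ by multiplying by the test functions, pushing forward by diagonal
maps and projections, and differentiating. Now a sum of covectors in one
closed cone lies in that cone, and it vanishes only if each summand does. So
by (c) no element of the wave front set of $a$, as a distribution in
$(\tau,y_1,\ldots,y_l)$, has a one-sided spacetime part.

By \eqref{eq:Wick}, the contribution of this term to the $n$th moment of
$\omega(A\,\cdot)$ at $(z_1,\ldots,z_n)$ is a linear combination of the
symmetrizations of
\begin{equation}\label{eq:moment}
\int\Big[a(y)\prod_{i=1}^rW^{(\tau)}(y_i,z_i)\Big]
w_{l+n-2r}(y_{r+1},\ldots,y_l,z_{r+1},\ldots,z_n)\,dy.
\end{equation}
For each factor in the bracket choose a covector which is zero or lies in its
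wave front set, and suppose that the $y$ components of the sum vanish. The
$y_i$ components coming from the factors $W^{(\tau)}$ all lie in the same
cone. Hence the covector of $a$ has a one-sided spacetime part, and so it is
zero. Then the $y_i$ components of the remaining covectors vanish, and so
these covectors are zero too. By H\"ormander's product criterion the bracket
is well defined, and its wave front set has no element with vanishing $y$
components. It is compactly supported in $y$, so it is a smooth function of
$(\tau,z_1,\ldots,z_r)$ with values in compactly supported distributions in
$y$; see \cite[Section~8.2]{Hor}.

Thus \eqref{eq:moment} is smooth in $(\tau,z)$, and depends continuously on
$w_{l+n-2r}$. It is independent of $\tau$ for $\tau\leq0$, so Taylor's formula
gives the last claim. For $\omega(\cdot\,A)$ the two cones are interchanged.
\end{proof}

For two switching functions put $Z(\chi,\chi')=S(I[\chi'])^{-1}S(I[\chi])$,
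where both are cut off in the same way after $\supp(\chi-\chi')$. By
\eqref{eq:causal} this is independent of the cutoff, and
$$
B_\chi=Z(\chi,\chi')^{-1}B_{\chi'}Z(\chi,\chi')
$$
if $B$ is supported at times later than $\supp(\chi-\chi')$. Let
$$
\omega_k=\omega\big(Z(\chi,\theta_k)^{-1}\,\cdot\,Z(\chi,\theta_k)\big),
\qquad Z_k=Z(\theta_k,\theta_{k+1}).
$$
By Lemma~\ref{lem:mult} the $\omega_k$ are Hadamard functionals. For large $k$
and $B$ supported in $t>2$,
\begin{equation}\label{eq:step}
\omega_{k+1}=\omega_k(Z_k^{-1}\,\cdot\,Z_k),\qquad
\EE(B^k)=\omega_k\big((B^k)_{\theta_k}\big).
\end{equation}
Let $w(k)=(w_n(k))_{n\geq0}$ consist of the Cauchy data at $t=k$ of the
moments of $\omega_k$ relative to $W_k$. Thus
$w_n(k)=\sum_j\lambda^jw_n^j(k)$ with $w_n^j(k)\in\cD_n$, and $w_0(k)=1$.

We give the component $w_n^j$ the {\em weight} $n+pj$; there are finitely many
components of each weight. A {\em matrix of order $r$} is a
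$\Cx[[\lambda]]$-linear map on such sequences for which each component of the
image, of weight $\nu$ say, is a continuous linear function of the components
of weight at most $\nu+r$. Orders add under composition. Let $\cU_k$ and $\cU$
be the diagonal matrices with entries $U(k+1,k)^{\otimes n}$ and
$U_0(1)^{\otimes n}$.

\begin{prop}\label{prop:recursion}
There is a matrix $\cN$ of order $-2$, independent of $g,\chi,\omega$ and with
$(\cN w)_0=0$, such that
\begin{equation}\label{eq:recursion}
w(k+1)=(\cU+\cN)w(k)+\mathsf r(k),\qquad \mathsf r(k)=O(k^{-\infty}),
\end{equation}
componentwise. For $B$ supported in $t>2$ there is a $\Cx[[\lambda]]$-linear
functional $b_B$, independent of $g,\chi,\omega$, each coefficient of which
depends continuously on finitely many components, such that
\begin{equation}\label{eq:readout}
\EE(B^k)=b_B(w(k))+O(k^{-\infty}).
\end{equation}
This holds uniformly for the observables $B^\sigma$, $0\leq\sigma\leq1$, and
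$b_{B^\sigma}$ is continuous in $\sigma$. If $g=g_0$ for large $t$, both
errors vanish for large $k$.
\end{prop}

\begin{proof}
Say that $\sum\lambda^iA_i\in\cA[[\lambda]]$ has order $r$ if
$\deg A_i\leq r+pi$ for all $i$. Let $F_k=I[\theta_k-\theta_{k+1}]$. By (b)
and \eqref{eq:Wick}, $Z_k^{\pm1}$ equals the pointwise exponential
$e^{\pm\imath F_k}$, which has order $0$, modulo order $-2$. Let $A$ have
degree $n$, and write $Z_k^{-1}AZ_k=A+Z_k^{-1}[A,Z_k]$. In the commutator the
terms $l=0$ of \eqref{eq:Wick} cancel, and those with $l\geq2$ have order
$n-4$. The terms $l=1$ give $-\imath\langle A^{(1)},GZ_k^{(1)}\rangle$. The
exponentials cancel, and we obtain
\begin{equation}\label{eq:tree}
Z_k^{-1}AZ_k=A+\big\langle A^{(1)},GF_k^{(1)}\big\rangle
\quad\text{modulo order}\ n-4.
\end{equation}
The second term has order $n-2$. Hence conjugation by $Z_k$ acts on moments as
the identity plus a matrix of order $-2$.

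Next, let $R_k=W_k-W_{k+1}$. Passing from $W_k$ to $W_{k+1}$ replaces $w_n$ by
\begin{equation}\label{eq:reorder}
w_n+\sum_{i<i'}R_k(z_i,z_{i'})\,w_{n-2}+\cdots,
\end{equation}
where $w_{n-2}$ is evaluated at the remaining variables, and the dots stand
for the terms with two or more disjoint pairs. Finally we take Cauchy data at
$t=k+1$. Altogether
\begin{equation}\label{eq:exact}
w(k+1)=(\cU_k+\cN_k)w(k),
\end{equation}
where $\cN_k$ has order $-2$, and $(\cN_kw)_0=0$ because $Z_k^{-1}Z_k=1$.

To see that the entries are continuous and converge, we translate by
$\Theta_k$, use (a), and put $\tau=1/k$. The map \eqref{eq:exact} then
consists of three operations. The first is solving the Cauchy problem for
$g^{(\tau)}$ on $K=[0,T]\times\Sigma_\delta$ in each variable, with $T$ fixed;
this is smooth in $\tau$. The second is, at each order in $\lambda$, a finite
number of the multiplications of Lemma~\ref{lem:mult}, with test functions
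independent of $k$. The third is \eqref{eq:reorder}. Here $\Theta_{k+1}^*R_k$
is the value at $\tau=1/k$ of
$$
\Theta_1^*W^{(\tau)}-W^{(\tau/(1+\tau))},\qquad t>-1.
$$
This is the difference of two smooth families of Hadamard two-point functions
for the same metrics. It is symmetric in the two spacetime variables, while
the Hadamard wave front set is disjoint from its transpose. So it is smooth in
all variables, including $\tau$, and for $\tau\leq0$ it is the kernel $R$ of
\eqref{eq:R}. Letting $\cN$ be the matrix obtained at $\tau=0$, we conclude
that the entries of $\cU_k-\cU$ and $\cN_k-\cN$ are $O(k^{-\infty})$.

For a fixed large $k_0$, \eqref{eq:exact} gives
$$
w_n^j(k)=U(k,k_0)^{\otimes n}w_n^j(k_0)
+\sum_{k_0\leq l<k}U(k,l+1)^{\otimes n}\big(\cN_lw(l)\big)_n^j.
$$
By Lemma~\ref{lem:bounded} and induction on the weight,
$k^{-(n+pj)/2}w_n^j(k)$ is bounded in $\cD_n$. Thus \eqref{eq:exact} implies
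\eqref{eq:recursion}.

Similarly, by \eqref{eq:step}, $\EE(B^k)$ is the zeroth moment of
$\omega_k((B^k)_{\theta_k}\,\cdot)$. After translation the test functions are
independent of $k$, so Lemma~\ref{lem:mult} and the polynomial bound give
\eqref{eq:readout}. In that lemma $\sigma$ can be carried along as a smooth
parameter. If $g=g_0$ for large $t$, then $g^{(\tau)}=g_0$ for small $\tau$,
which gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:decay}, the powers of $U_0(1)^{\otimes n}$ are $O(e^{-\alpha k})$
for $n\geq1$. So $\Id-U_0(1)^{\otimes n}$ is inverted on $\cD_n$ by its
Neumann series. By induction on the weight there is exactly one sequence
$w(\infty)$ with
$$
w(\infty)=(\cU+\cN)w(\infty),\qquad w_0(\infty)=1.
$$
The difference $e(k)=w(k)-w(\infty)$ has $e_0(k)=0$, and for $n\geq1$
\begin{equation}\label{eq:error}
e_n^j(k+1)=U_0(1)^{\otimes n}e_n^j(k)+\big(\cN e(k)+\mathsf r(k)\big)_n^j.
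\end{equation}
Here $\cN e(k)$ involves only components of lower weight. Convolution with
$e^{-\alpha k}$ preserves rapid decay, so by induction $e(k)=O(k^{-\infty})$.
If $\mathsf r(k)$ vanishes for large $k$, the same induction gives
$e(k)=O(e^{-\alpha'k})$.

Translating $B$ by a fixed time, we may assume that it is supported in $t>2$.
Put $\EE_\infty(B)=b_B(w(\infty))$; this does not depend on $g,\chi,\omega$.
By \eqref{eq:readout}, $\EE(B^{k+\sigma})$ tends to $\EE_\infty(B^\sigma)$ at
the stated rate, uniformly for $\sigma\in[0,1]$. On the other hand, by (a),
$\EE(B^{k+\sigma})$ is the correlation function of $B^k$ for the pullbacks of
$g,\chi,\omega$ by $\Theta_\sigma$. The argument applies to these as well,
since the position of the initial time played no role. Hence
$\EE_\infty(B^\sigma)=\EE_\infty(B)$, and the proof is complete.
\end{proof}

\section{Relaxation in the presence of a zero resonance}\label{sec:massless}
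We now assume \eqref{eq:decay0}. The recursion \eqref{eq:recursion} then has
non-decaying directions, namely the moments of the constant mode, and we need
to compute two numbers. In the next lemma the metric is $g_0$, and we apply
$q$ to a solution by applying it to its Cauchy data at any time; this is
consistent since \eqref{eq:decay0} gives $qU_0(t)=q$.

Near a horizon $r=r_i$ let $\rho=\pm(r-r_i)$ be positive in $\Omega$. The
metric density is $\varrho^2\,dt\,d\rho\,d\varsigma$, where
$d\varsigma=\Xi^{-1}\sin\vartheta\,d\vartheta\,d\psi$. Put $\sn_i=r_i^2+a^2$,
so that $\sA_i=\int\sn_i\,d\varsigma$ and
$\Delta=2\kappa_i\sn_i\rho+O(\rho^2)$. In the regular coordinates
\eqref{eq:KdS} gives
\begin{equation}\label{eq:horizon}
\varrho^2\Box_{g_0}=2\sn_i\pa_\rho
\big(\kappa_i\rho\pa_\rho+\pa_t+\Xi a\sn_i^{-1}\pa_\psi\big)+\tilde P,
\end{equation}
where $\tilde P$ is a second order operator generated by $\rho\pa_\rho$,
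$\pa_t$ and vector fields on $\sphere^2$. The same formula holds on de Sitter
space, with $r=|y|$, $a=0$, $r_i=H^{-1}$ and $\kappa_i=H$. The following
computation is a form of the horizon scaling limit of \cite{FH,KW}, arranged
as a boundary pairing as in \cite{Vasy:Pos}.

\begin{lemma}\label{lem:constants}
For $f\in\CI_c$ we have $q(Gf)=\sA^{-1}\int_\Omega f\,dg_0$. The kernel $R$ of
\eqref{eq:R} satisfies $(q\otimes q)(R)=D$.
\end{lemma}

\begin{proof}
Let $h\in\CI(\RR)$ be real, $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. On a
large bounded time interval, and for small $\ep$, let $h_\ep$ equal
$h(\rho e^{-\kappa_it}/\ep)$ near the $i$th horizon, and equal the
characteristic function $1_\Omega$ elsewhere. By \eqref{eq:horizon}, $Ph_\ep$
is uniformly bounded and is supported in $|\rho|\leq C\ep$. So $Ph_\ep\to0$ in
$L^2$, and in particular $P1_\Omega=0$.

It follows that for a smooth solution $u$ the quantity
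$$
\ell(u)=\int_\Omega P(\theta u)\,dg_0=-\langle f_0,u\rangle,\qquad
f_0=[P,\theta]1_\Omega,
$$
does not change when $\theta$ is translated. By \eqref{eq:decay0},
$\ell=\ell(1)q$. By \eqref{eq:horizon},
$\varrho^2g_0^{-1}(d\rho,dt)=\sn_i$ on the horizon, so the divergence theorem
gives $\ell(1)=\sum\int\sn_i\,d\varsigma=\sA$. If $\theta$ is translated to
the future of $\supp f$, then $\theta Gf=\theta E_\ret f$. Moreover the
support of $(1-\theta)E_\ret f$ meets $\overline\Omega$ in a compact set.
Hence $\ell(Gf)=\int_\Omega PE_\ret f\,dg_0$, which is the first claim.

Let $f_\ep=[P,\theta]h_\ep$. These real test functions are bounded in $H^{-1}$
and tend to $f_0$. With the superscript $1$ denoting translation by time $1$
as before,
$$
\sA^2(q\otimes q)(R)=R(f_0,f_0)
=\lim_{\ep\to0}\big(W(f_\ep^1,f_\ep^1)-W(f_\ep,f_\ep)\big).
$$
Now
$$
f_\ep^1-[P,\theta]h_\ep^1
=P\big((\theta_1-\theta)h_\ep^1\big)-(\theta_1-\theta)Ph_\ep^1.
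$$
The first term on the right is annihilated by $W$. The second tends to $0$ in
$L^2$, and $W$ gains one derivative by \eqref{eq:Hadamard}. So we may replace
$f_\ep^1$ by $[P,\theta]h_\ep^1$. With $h_\ep^\pm=h_\ep^1\pm h_\ep$, the limit
is therefore that of $(\re W)([P,\theta]h_\ep^+,[P,\theta]h_\ep^-)$.

By \eqref{eq:Hadamard}, $\re W=-\frac\imath2G(2\Pi-\Id)$ up to a smooth
kernel, and the latter does not contribute because $h_\ep^-\to0$ in $L^2$.
Since $Ph_\ep^+\to0$ in $L^2$, uniqueness for the forward and backward
problems gives
$$
E_\ret[P,\theta]h_\ep^+=\theta h_\ep^++o(1),\qquad
E_\adv[P,\theta]h_\ep^+=(\theta-1)h_\ep^++o(1)
$$
in $H^1_{\mathrm{loc}}$ on our time interval. As $G$ is antisymmetric, we find
$$
\sA^2(q\otimes q)(R)=\lim_{\ep\to0}\langle h_\ep^+,Yh_\ep^-\rangle,\qquad
Y=\tfrac\imath2(2\Pi-\Id)[P,\theta]\in\Psi^1.
$$
At a conormal vector $\xi\,d\rho$ of the horizon, $2\Pi-\Id$ has symbol
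$\operatorname{sgn}\xi$. So the principal symbol of $Y$ there is
$\sn_i\varrho^{-2}\theta'(t)|\xi|$.

Near the horizon put $X=\rho e^{-\kappa_it}/\ep$. Then $h_\ep^\pm=h^\pm(X)$,
where $h^\pm=h(e^{\kappa_i}\,\cdot)\pm h$, and $h^-$ has compact support.
Rescaling the oscillatory integral shows that $\ep e^{\kappa_it}Yh_\ep^-$ is
uniformly bounded, and converges pointwise in $(t,X,\vartheta,\psi)$ to
$\sn_i\varrho^{-2}\theta'\,|D_X|h^-$. It is also $O(X^{-2})$ uniformly in
$\ep$, since the kernel of a first order operator in the variable $\rho$ is
$O(|\rho-\rho'|^{-2})$. Away from the horizons $Yh_\ep^-=O(\ep)$. By dominated
convergence the $i$th horizon contributes
$$
\sA_i\int h^+\,|D_X|h^-\,dX
=\frac{\sA_i}{2\pi}\int_\RR
\frac{|\widehat{h'}(e^{-\kappa_i}\xi)|^2-|\widehat{h'}(\xi)|^2}{|\xi|}\,d\xi
=\frac{\kappa_i\sA_i}{\pi}.
$$
The last step is Frullani's integral, with $\widehat{h'}(0)=1$.
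\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:massless}]
We identify a sequence $\mu=(\mu_n)$ in $\Cx[[\lambda]]$ with the functional
$\varphi^n\mapsto\mu_n$ on $\Cx[\varphi][[\lambda]]$. A matrix of order $-r$
on such sequences is then the transpose of an operator lowering the order by
at least $r$. Let
$$
(\iota_0\mu)_n=\mu_n\one^{\otimes n},\qquad (Qw)_n=q^{\otimes n}(w_n).
$$
We have $Q\iota_0=\Id$, $\cU\iota_0=\iota_0$ and $Q\cU=Q$. By
\eqref{eq:decay0} the powers of $\cU$ decay exponentially on each component of
$\Ker Q$, so $\Id-\cU$ is invertible there.

Consider the equation
$$
\iota=\iota_0+(\Id-\cU)^{-1}(\Id-\iota Q)\cN\iota
$$
for a matrix $\iota$ of order $0$ with $Q\iota=\Id$. The right hand side makes
sense, since $\Id-\iota Q$ maps into $\Ker Q$, and it is a matrix of the same
kind. A change of $\iota$ of order $r$ changes it by a matrix of order $r-2$.
Thus under iteration each component stabilizes, and we get a solution with
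$\iota-\iota_0$ of order $-2$. The equation says that
\begin{equation}\label{eq:invariant}
(\cU+\cN)\iota=\iota\cK,\qquad\cK=\Id+Q\cN\iota.
\end{equation}
As $\cK-\Id$ has order $-2$, the series for $\log\cK$ is finite in each
component. We let $\cL$ be the operator whose transpose is $\log\cK$. Then
$\cL1=0$, because $(\cN w)_0=0$, and the entries of $\cK^k$ are polynomials in
$k\in\mathbb Z$.

Modulo order $-4$ we have $\log\cK=Q\cN\iota_0$, and to this accuracy $\cN$ is
given by the second terms of \eqref{eq:tree} and \eqref{eq:reorder}. At the
constant solution $u=\varphi$ we have
$GF_0^{(1)}=-\lambda\cV'(\varphi)G((\theta-\theta_1)\zeta)$. Since $\zeta=1$
on $\Omega$ and $\int(\theta-\theta_1)\,dt=1$, Lemma~\ref{lem:constants} gives
$q(G((\theta-\theta_1)\zeta))=\gamma$. Using the second part of that lemma as
well, we get
$$
(Q\cN\iota_0\mu)_n=\binom n2D\,\mu(\varphi^{n-2})
-\lambda\gamma n\,\mu(\varphi^{n-1}\cV')=\mu(\cL_0\varphi^n),
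$$
up to a matrix of order $-4$. So $\cL-\cL_0$ lowers the order by at least $4$.

Now let $e(k)=(\Id-\iota Q)w(k)\in\Ker Q$. By \eqref{eq:recursion} and
\eqref{eq:invariant},
\begin{align*}
e(k+1)&=\cU e(k)+(\Id-\iota Q)\big(\cN e(k)+\mathsf r(k)\big),\\
Qw(k+1)&=\cK Qw(k)+Q\big(\cN e(k)+\mathsf r(k)\big).
\end{align*}
The first equation gives $e(k)=O(k^{-\infty})$ by induction on the weight, as
in \eqref{eq:error}. The second then shows that $\cK^{-k}Qw(k)$ converges
rapidly to some $\mu$, with $\mu_0=1$. Hence
$$
w(k)=\iota\cK^k\mu+O(k^{-\infty}).
$$
For $B$ supported in $t>2$ define $\pi_B$ by requiring
$b_B(\iota\mu')=\mu'(\pi_B)$ for all $\mu'$. By \eqref{eq:readout},
$$
\EE(B^{k+\sigma})=\mu(e^{k\cL}\pi_{B^\sigma})+O(k^{-\infty}),
$$
uniformly for $\sigma\in[0,1]$. This proves \eqref{eq:Markov} for integer $s$.

The same argument with time step $1/N$ shows that, on $N^{-1}\mathbb Z$, each
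coefficient of $\EE(B^s)$ is a polynomial in $s$ up to $O(s^{-\infty})$.
Restriction to the integers identifies this polynomial. Therefore
$\mu(e^{k\cL}\pi_{B^\sigma})=\mu(e^{(k+\sigma)\cL}\pi_B)$ for rational
$\sigma$, and by continuity for all $\sigma\in[0,1]$. This gives
\eqref{eq:Markov} for real $s$. For general $B$ we put
$\pi_B=e^{-l\cL}\pi_{B^l}$, with $l$ a large integer.

Finally let $\cV$ be a multiple of $\phi^p$, $B=\phi(f_1)\cdots\phi(f_n)$, and
$c=\prod\int f_i\,dg_0$. By (b) and \eqref{eq:Wick}, $B_\theta$ equals
$\prod\langle f_i,u\rangle$ modulo order $n-2$. Hence $\pi_B=c\varphi^n$
modulo order $n-2$, and $\cL^l\pi_B=c\cL_0^l\varphi^n$ modulo order $n-2l-2$.
Every monomial in $\cL_0^l\varphi^n$ has order exactly $n-2l$. A monomial of
order at most $-pj$ is either $\lambda^j$ or is divisible by $\lambda^{j+1}$.
So the coefficient of $\lambda^js^l$ in $\mu(e^{s\cL}\pi_B)$ vanishes for
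$2l>n+pj$, and for $2l=n+pj$ it agrees with that of
$c(e^{s\cL_0}\varphi^n)|_{\varphi=0}$. The latter has no other terms, which
proves the claim about \eqref{eq:leading}.
\end{proof}

\section{Kerr-de Sitter and asymptotically de Sitter problems}
\label{sec:examples}
It remains to go through the hypotheses in the examples, and to identify the
limit.

On de Sitter space (i) is immediate, and (iii) holds because the spatial part
of the covector decays like $e^{-Ht}$. In the coordinates $y'=e^{-Ht}y$ the
equation is
$$
\pa_t^2u+3H\pa_tu-e^{-2Ht}\textstyle\sum_j\pa_{y_j'}^2u+m^2u=0,
$$
and we may solve it on a large torus. It commutes with $\pa_{y'}$. If $m>0$,
the energy, corrected by a small multiple of $\re\int\bar u\,\pa_tu$, decays
exponentially, which gives \eqref{eq:decay}. If $m=0$ the energy is
$O(e^{-2Ht})$, so $u$ converges exponentially in $\CI$ to a function
$u_\infty(y')$. This gives \eqref{eq:decay0}, with $q=u_\infty(0)$.

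Now let $g=\varkappa^{-2}(-d\varkappa^2+\mathsf h(\varkappa))$ be any
four-dimensional asymptotically de Sitter metric, with $\mathsf h$ smooth up
to the future boundary $\varkappa=0$. Let $y'$ be normal coordinates for
$\mathsf h(0)$ at a boundary point. In the coordinates $t=-\log\varkappa$,
$y=y'/\varkappa$ the metric satisfies (i) and (ii) for large $t$, with
$\beta=H=1$. So both theorems apply in the backward light cone of every point
of future infinity. In particular, for $m>0$ the choice of a Hadamard
two-point function on such a space, which is closely related to the problem
raised at the end of \cite{Vasy:Pos}, is invisible to every late observer, to
all orders in any interaction.

For the metrics \eqref{eq:KdS}, (i) holds because $\Delta<0$ near $\pa\Sigma$.
To check (iii), note that $\xi_t$ and the sum of the last two terms of
\eqref{eq:KdS} are conserved along null bicharacteristics, and that they bound
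all components of the covector except $\xi_r$. If $|\xi_r|$ is much larger
than these components, the covector is close to the conormal bundle of a
horizon. There \eqref{eq:horizon} shows that $d\log|\xi_r|/dt$ is close to
$-\kappa_i<0$. Thus $|\xi_r|$ stays bounded by a multiple of the initial size
of the covector.

For the decay hypothesis we rely on known results. On every subextremal
Kerr-de Sitter space, Petersen and Vasy \cite{PV}, extending \cite{Vasy:KdS},
show the following for small $\alpha>0$ and large $N$. The forward solution of
$Pu=f\in e^{-\alpha t}H^N$ is a finite sum of generalized quasinormal modes
and a remainder in $e^{-\alpha t}H^N$, which depends continuously on $f$. By
cutting off solutions in time, \eqref{eq:decay} follows if there are no
non-decaying modes, and \eqref{eq:decay0} follows if the constants are the
only ones. For $m=0$ and for small $m>0$ this is known for slowly rotating
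black holes \cite{Dyatlov}, and for all $|a|/\mathsf M<1$ if
$\Lambda\mathsf M^2$ is sufficiently small \cite{Hintz}; see
\cite[Lemma~3.5]{HV:Semi} for the passage to $m>0$. On Schwarzschild-de Sitter
and subextremal Reissner-Nordstr\"om-de Sitter spaces the corresponding decay
holds for all $m\geq0$. These results are collected in \cite{HK}. In all of
these cases our theorems are unconditional; for other Kerr-de Sitter
parameters their only hypothesis is mode stability.

The term of order zero of $\EE_\infty$ is the quasifree state with the
two-point function $W_\infty$ of Proposition~\ref{prop:free}, as one sees by
taking this state for $\omega$. The Bunch-Davies state, and the Unruh states
of \cite{HWZ,Klein}, are stationary and Hadamard. So by uniqueness they
coincide with it wherever they have been constructed. These states have the
property that
\begin{equation}\label{eq:faithful}
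f\in\CI_c,\quad W_\infty(\bar f,f)=0\quad\Longrightarrow\quad Gf=0.
\end{equation}
For the Bunch-Davies state this follows from the Reeh-Schlieder theorem
\cite{BEM}. For the Unruh state, $W_\infty(\bar f,f)$ and $W_\infty(f,\bar f)$
are by definition squared norms of the two frequency halves, in the affine
parameter, of the restrictions of $Gf$ to the extended past horizons. These
restrictions vanish on a half line, so if one half is zero then so is the
other. The Cauchy-Schwarz inequality then gives
$W_\infty f=\overline{W_\infty}f=0$, whence $Gf=0$.

Property \eqref{eq:faithful} implies the positivity of the interacting limit.
Let $\omega_\infty$ be the Hadamard functional on $\{t>0,\ x>\delta\}$ whose
moments have Cauchy data $w(\infty)$, so that
$\EE_\infty(B)=\omega_\infty(B_\theta)$ for $B$ supported in $t>2$. Its
moments are real, since we may start from a state and the $Z_k$ are unitary.
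Suppose that the term of order zero of $\omega_\infty(A^*A)$ vanishes, where
$A\in\cA$ has kernels $a_n$ relative to $W_\infty$. Then
$W_\infty^{\otimes n}a_n=0$ for all $n$. Pairing $a_n$ with smooth functions
in all variables but one gives a distribution which is microlocally smooth on
the characteristic set, and which therefore acts on solutions like a test
function. Applying \eqref{eq:faithful} in one variable after another, we see
that $a_n$ annihilates all products of smooth solutions, so $A=0$. Hence for
every nonzero $A\in\cA[[\lambda]]$ the series $\omega_\infty(A^*A)$ is real
and has a positive leading coefficient.

We close with two problems which this method leaves open. Our statements
concern each order in $\lambda$, and say nothing about the summation of the
series. Further, on asymptotically flat black hole spacetimes $\Sigma$ is not
compact and waves decay only polynomially. The recursion
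\eqref{eq:recursion} would then have to be studied in weighted spaces, and it
would be interesting to see whether it produces the growth predicted in
\cite{AGP}.

\end{document}
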